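\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}{Corollary}[mainthm]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fk}{\mathfrak{k}}
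\newcommand{\fm}{\mathfrak{m}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\quo}{/\!/}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\Large\bf Conical symplectic resolutions as abelian quotients:\\
Cox spaces and hyperk\"ahler metrics}
\bigskip

{\small
\begin{quote}
\noindent{\em Abstract.}
We show that every conical symplectic singularity, together with all of its
crepant projective partial resolutions, is obtained by Hamiltonian reduction
from one torus action on a $\Q$-factorial terminal symplectic cone. This proves
the conjecture on Hamiltonian Cox spaces, which Bellamy and Gannon established
for nilpotent cones. The same torus action accounts for all filtered
quantizations of the singularity.

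Combining this with Odaka's recent theorem that symplectic singularities are
hyperk\"ahler cones, we construct a complete hyperk\"ahler metric in every ample
class on every conical symplectic resolution.
\end{quote}}

\section{Introduction}

\begin{quote}
\textsl{It is conjectured that $Z$ should be a conic symplectic singularity with
$\Q$-factorial terminal singularities, equipped with a Hamiltonian action of a
torus $T$ such that the original singularity $X$ and all crepant projective
partial resolutions of $X$ can be obtained as Hamiltonian reductions of $Z$ by
$T$ at suitable choices of the stability parameter.}

\hfill --Gwyn Bellamy and Tom Gannon \cite{BG}
\end{quote}

We prove this conjecture, and then put it to work in differential geometry. The
best understood symplectic resolutions, such as quiver varieties and hypertoric
varieties, come to us as quotients. A presentation of that kind supplies
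deformations, birational models, quantizations and hyperk\"ahler metrics all at
once. An abstract resolution comes with no presentation, and the conjecture says
that one can always be found, with an abelian group. The price is that the space
upstairs, called the {\bf Hamiltonian Cox space}, is usually singular.

The guiding example is the nilpotent cone of a simply connected semisimple group
$G$. Here Bellamy and Gannon \cite{BG} prove the conjecture, with $Z$ the affine
closure of $T^*(G/U)$, whose singularities were shown to be symplectic by Gannon
\cite{Gan}. For $G=\operatorname{SL}_n$ this space is the hyperk\"ahler implosion
of Dancer, Kirwan and Swann \cite{DKS}. The idea of recovering metrics as torus
quotients of such a space goes back to their work.

Complete hyperk\"ahler metrics on symplectic resolutions have been built family
by family, for instance by Kronheimer for Kleinian singularities \cite{Kro}, by
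Nakajima for quiver varieties \cite{Nak}, and by Joyce for finite quotients
\cite{Joy}. The analytic method of Conlon, Degeratu and Rochon \cite{CDR} applies
to certain Calabi--Yau cones with orbifold links. Starting from a general
hyperk\"ahler cone, Bielawski and Foscolo \cite{BF} construct metrics on its
deformations, but these are in general incomplete.

Our method is taken from Braden, Proudfoot and Webster \cite{BPW}. They study an
abstract resolution through its Poisson deformations, whose general fibre is
affine, and they assemble sections of line bundles into a coordinate ring for the
quantized resolution. At a key point \cite[\S\S 2.1, 4.3]{BPW} they use Kaledin's
observation \cite{Kal06b} that the punctured total space of a line bundle on its
twistor deformation is symplectic. We do this for all line bundles at once and
pass to the affine closure. The affine general fibre then controls the boundary
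that has been added.

In Section \ref{sec:cones} we recall the deformation theory of a conical
symplectic singularity and compare divisors on the deformation with divisors on
the central fibre. In Section \ref{sec:cox} we define $Z$ as the spectrum of a
Cox ring, in the sense of Hu and Keel \cite{HK}, and prove the conjecture
(Propositions \ref{conical}--\ref{reductions}).

\begin{mainthm}\label{A}
Let $X$ be a conical symplectic singularity. Its Hamiltonian Cox space $Z$ is a
conical symplectic singularity which is $\Q$-factorial and terminal, and which
carries a Hamiltonian action of a torus $T$. Every crepant projective partial
resolution of $X$, including $X$ itself, is isomorphic as a Poisson scheme over
$X$ to the reduction $\mu^{-1}(0)\quo_{\!\theta}\,T$ for some character $\theta$.
\end{mainthm}

We do not assume that $X$ admits a symplectic resolution. The theorem has a
quantum counterpart, proved in Section \ref{sec:quant}.

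\begin{maincor}\label{A1}
The cone $Z$ has a unique filtered quantization, and every filtered quantization
of $X$ is a quantum Hamiltonian reduction of it by $T$.
\end{maincor}

Section \ref{sec:metrics} is about metrics. Theorem \ref{A} trades a resolution
for a cone of larger dimension, and a recent preprint of Odaka \cite{Oda} provides
hyperk\"ahler metrics on cones. We show that the cone metric can be adapted to our
symplectic form and our torus, and that the relevant level sets of the moment map
do not accumulate on the singular locus. Odaka's theorem, in the form stated as
Theorem \ref{odaka}, is an input to the next result. Theorem \ref{A} and
Corollary \ref{A1} do not depend on it.

\begin{mainthm}\label{B}
Let $Y$ be a conical symplectic resolution, let $\theta\in H^2(Y;\R)$ lie in its
ample cone, and let $Y_\lambda$ be any fibre of its universal Poisson deformation.
Then $Y_\lambda$ carries a complete hyperk\"ahler metric with K\"ahler class
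$\theta$ whose holomorphic symplectic form is the given one. On $Y=Y_0$, the unit
circle of the conical action acts by isometries.
\end{mainthm}

In particular, the feature of the known examples noted in \cite[Remark 2.3]{BPW}
holds in general. We do not address the uniqueness or the asymptotics of these
metrics.

\section{Conical symplectic singularities}\label{sec:cones}

We work over $\C$ and write $\bS:=\C^\times$. An open set is {\bf big} if its
complement has codimension at least 2. A normal variety has {\bf symplectic
singularities} if its smooth locus carries a symplectic form that extends to a
regular 2-form on a resolution. A {\bf conical symplectic singularity} is an
affine variety $X$ of this kind with an action of $\bS$ such that $\C[X]$ is
positively graded (weights are non-negative and only constants have weight zero)
and the form has weight $n>0$. We fix such an $X$, of dimension $2d>0$.

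We use three general facts. A rational Gorenstein variety with a symplectic form
on its smooth locus has symplectic singularities \cite[Theorem 6]{Nam01a}. A
variety with symplectic singularities has finitely many symplectic leaves
\cite[2.3]{Kal06a}. It is terminal if and only if its singular locus has
codimension at least 4 \cite{Nam01b}.

A {\bf crepant projective partial resolution} of $X$ is a normal variety with a
crepant projective birational morphism to $X$. By \cite[1.4.3]{BCHM}, each is
dominated by one that is $\Q$-factorial and terminal. Fix such a terminalization
$Y\to X$; the action of $\bS$ lifts to it \cite{Nam08}. If $Y$ is smooth, it is a
{\bf conical symplectic resolution}. Since $Y$ is Cohen--Macaulay and smooth in
codimension 3, Kawamata--Viehweg vanishing gives
\begin{equation}\label{KV}
H^i(Y^\reg;L)=H^i(Y;L)=0\qquad(i=1,2)
\end{equation}
for every line bundle $L$ on $Y$ that is nef over $X$.

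\subsection{Deformations}

Put $\fh:=H^2(Y^\reg;\C)$ and $r:=\dim\fh$. The following statement collects
results of Namikawa \cite{Nam08,Nam10,Nam11,Nam15}; see also \cite[\S 2]{Los22},
and \cite[\S 2]{BPW} for smooth $Y$. Part (d) is the normalization by the period
map \cite[\S 2.1]{Los12}.

\begin{theorem}[Namikawa]\label{nami}
The group $\Cl(Y)$ is finitely generated, and the first Chern class identifies
$\Cl(Y)\otimes\C$ with $\fh$. The universal Poisson deformation of $Y$ is a flat
$\bS$-equivariant family $\pi\colon\sY\to\fh$, where $\fh^*$ has weight $n$, with
the following properties.
\begin{itemize}
\item[(a)] The ring $\C[\sY]$ is finitely generated and positively graded. Its
spectrum $\sX$ is flat over $\fh$ with central fibre $X$, and $\sY\to\sX$ is
projective.
\item[(b)] The map $\sY\to\sX$ is an isomorphism over a dense open subset
$\fh'\subset\fh$.
\item[(c)] Every line bundle on $Y$ extends to $\sY$.
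\item[(d)] The smooth locus $\sY^\circ$ of $\pi$ carries a relative symplectic
form $\omega$ of weight $n$. The first order term at $0$ of its relative de Rham
class is the identity element of $\fh^*\otimes H^2(Y^\reg;\C)$.
\item[(e)] The deformation $\sX$ of $X$ does not depend on the choice of $Y$. It
is the pullback of the universal Poisson deformation of $X$ along $\fh\to\fh/W$,
for a finite linear group $W$.
\end{itemize}
\end{theorem}

\begin{lemma}\label{small}
The varieties $\sX$ and $\sY$ are Gorenstein and canonical. The complement of
$\sY^\circ$ meets each fibre of $\pi$ in codimension at least 4, and $\sY\to\sX$
is small.
\end{lemma}

\begin{proof}
By (a), every nonempty closed $\bS$-stable subset of $\sX$ or $\sY$ meets the
central fibre, so open $\bS$-invariant conditions may be checked there. This gives
the first claim, because rational Gorenstein singularities deform \cite{Elk}. It
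gives the second by semicontinuity of fibre dimension. In the same way, the
exceptional locus of $\sY\to\sX$ has positive codimension in every fibre. By (b)
it misses the general fibre, so it has codimension at least 2.
\end{proof}

\subsection{Divisors}

For a linear subspace $\fk\subset\fh$, let $\sY^\circ_\fk$ be its preimage in
$\sY^\circ$.

\begin{lemma}\label{nakayama}
Let $\cC^0\to\cC^1\to\cdots$ be a complex of $\bS$-equivariant vector bundles on
$\sY^\circ$, with equivariant $\C[\fh]$-linear differentials, and let $i\le2$.
\begin{enumerate}
\item If $\bH^i(Y^\reg;\cC^\bullet|_{Y^\reg})=0$, then
$\bH^i(\sY^\circ_\fk;\cC^\bullet|_{\sY^\circ_\fk})=0$ for all $\fk$.
\item If $\sL$ is an equivariant line bundle on $\sY^\circ$ whose restriction $L$
satisfies $H^1(Y^\reg;L)=0$, then
$\Gamma(\sL)/\fh^*\Gamma(\sL)\cong\Gamma(Y^\reg;L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complement of $\sY^\circ_\fk$ in $\pi^{-1}(\fk)$ has codimension at least 4.
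Hence the direct images of a vector bundle along this inclusion are coherent in
degrees at most 2 \cite[VIII.2.3]{SGA2}. As $\sY\to\sX$ is proper, the groups
$H^j(\sY^\circ_\fk;\cC^k)$ with $j\le2$ are finitely generated graded
$\C[\sX]$-modules. The weights of $\bH^i(\sY^\circ_\fk;\cC^\bullet)$ are therefore
bounded below.

Now induct on $\dim\fk$, and let $t\in\fk^*$ be nonzero. By the long exact
sequence and the vanishing over $\ker t$, multiplication by $t$ is surjective on
$\bH^i(\sY^\circ_\fk;\cC^\bullet)$. Since $t$ raises weights, this group is zero,
which proves (1). For (2), part (1) gives $H^1(\sY^\circ_\fk;\sL)=0$ for all
$\fk$, and we restrict along a complete flag in $\fh$, one step at a time.
\end{proof}

In particular, \eqref{KV} implies that $H^1(\sY^\circ;\cO)=0$. Note also that
every line bundle on the smooth variety $\sY^\circ$ can be made
$\bS$-equivariant.

\begin{lemma}\label{class}
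The restriction map $\Cl(\sY)\to\Cl(Y)$ is injective. Consequently $\sY$ is
$\Q$-factorial, $\Pic(\sY)\cong\Pic(Y)$, and $\Cl(\sX)=\Cl(\sY)$ is a finitely
generated group with complexification $\fh$. A line bundle on $\sY$ that is ample
on $Y$ is ample.
\end{lemma}

\begin{proof}
Let $\sL$ be an equivariant line bundle on $\sY^\circ$ that is trivial on
$Y^\reg$. A trivializing section there is unique up to a scalar, hence
homogeneous. By Lemma \ref{nakayama}(2) it lifts to a homogeneous section of
$\sL$. Suppose that the lift has a zero. The closure of its zero locus is then an
$\bS$-stable divisor in $\sY$, so it meets $Y$. Since $Y$ is cut out by $r$
equations, the intersection has dimension at least $2d-1$ and thus meets $Y^\reg$.
This is a contradiction, so $\sL$ is trivial.

The second sentence of the lemma now follows from Theorem \ref{nami}(c), Lemma
\ref{small} and the $\Q$-factoriality of $Y$. For the third, the locus in $\sX$
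over which the bundle is relatively ample is open, $\bS$-stable, and contains the
vertex.
\end{proof}

\section{The Hamiltonian Cox space}\label{sec:cox}

Fix a torsion-free subgroup $\Lambda\subset\Cl(\sX)$ of finite index; our results
hold for every such choice. One may take $\Lambda=\Pic(\sY)$, since a torsion line
bundle on $Y$ descends to the cone $X$ by the basepoint-free theorem and is
therefore trivial. Choose $\bS$-stable Weil divisors $D_1,\dots,D_r$ that
represent a basis of $\Lambda$, and for $\chi=\sum\chi_i[D_i]$ put
$D_\chi:=\sum\chi_iD_i$.

\begin{definition}
The {\bf Hamiltonian Cox space} of $X$ is $Z:=\Spec\cR$, where
\[
\cR=\bigoplus_{\chi\in\Lambda}\cR_\chi
:=\bigoplus_{\chi\in\Lambda}\Gamma\big(\sX;\cO(D_\chi)\big)\,t^\chi
\;\subset\;\C(\sX)[t_1^{\pm1},\dots,t_r^{\pm1}].
\]
\end{definition}

Let $T$ be the torus with character lattice $\Lambda$. It acts on $Z$, with
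$f(gz)=\chi(g)f(z)$ for $f\in\cR_\chi$, and this action commutes with that of
$\bS$. Let $q\colon Z\to\sX$ be the quotient map. Let $p\colon P\to\sY^\circ$ be
the $T$-torsor defined by the line bundles $\cO(D_i)$. Finally, let $\sU$ be the
part of $\sY^\circ$ on which $\sY\to\sX$ is an isomorphism. By Lemma \ref{small},
it is big in both $\sY$ and $\sX$.

\begin{proposition}\label{conical}
The scheme $Z$ is a normal affine variety with finite class group. It contains
$q^{-1}(\sU)\subset P$ as big open subsets. There is a cocharacter of
$\bS\times T$, with positive first component, for which $\cR$ is positively
graded.
\end{proposition}

\begin{proof}
The variety $\sY$ is $\Q$-factorial and canonical, and it is crepant, projective
and birational over $\sX$. Thus $\cR$ is finitely generated by
\cite[1.1.9, 1.3.2]{BCHM}. We have $\cR=\C[P]$, so $\cR$ is normal. Let
$\chi\in\Lambda$ be ample on $\sY$. The affine sets $\{f\ne0\}\subset\sY$, with
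$f\in\cR_{k\chi}$ and $k>0$, form a basis of the topology. Their preimages show
that $P$ is quasi-affine, so $P$ is open in $Z$. The smaller open set
$q^{-1}(\sU)=p^{-1}(\sU)$ has the same functions as the normal affine variety $Z$,
and is therefore big. Hence $\Cl(Z)=\Cl(P)=\Cl(\sY)/\Lambda$ is finite.

Choose nonconstant generators $f_j$ of $\cR$ that are homogeneous for
$\bS\times T$. Suppose that a nontrivial monomial in the $f_j$ is invariant. It
lies in $\C[\sX]^\bS=\C$, so some $f_j=gt^\chi$ is a unit. Then
$\operatorname{div}(g)+D_\chi=0$, which forces $\chi=0$. Thus $f_j$ is a unit of
$\C[\sX]$, hence a constant, a contradiction. So $0$ is not in the convex hull of
the weights of the $f_j$, and some cocharacter is positive on all of them. Its
first component is positive because $\C[\sX]\ne\C$.
\end{proof}

\begin{example}
If $X$ is the Kleinian singularity of type $A_k$, then $\sX=\{uv=z_0\cdots z_k\}$,
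and $\Lambda=\Cl(\sX)$ gives $Z=\C^{2k+2}$. If $X$ is the nilpotent cone, then
$\sY=G\times_B\mathfrak b$, and the same choice gives
$P=G\times_U\mathfrak b=T^*(G/U)$. This recovers the space of \cite{BG}.
\end{example}

\subsection{The symplectic form}

The next result extends Kaledin's construction for a single line bundle
\cite{Kal06b}. The torsor $P$ kills the second cohomology, so the relative
symplectic form becomes exact on it.

\begin{proposition}\label{form}
There is a $T$-invariant symplectic form $\Omega$ of $\bS$-weight $n$ on $Z^\reg$
whose restriction to each fibre of $P\to\fh$ is $p^*\omega$. The action of $T$ has
a moment map $\mu$, which is the composite of $Z\to\fh$ with a linear isomorphism
$\fh\cong\ft^*$.
\end{proposition}

\begin{proof}
Let $P_0:=p^{-1}(Y^\reg)$. We first show that $H^2(P_0;\C)=0$. The variety
$Y^\reg$ has only constant units and has finitely generated Picard group, so
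$H^1(Y^\reg;\C)=0$ by the Kummer sequence. The Leray spectral sequence of $P_0$
has $E_2^{a,b}=H^a(Y^\reg;\C)\otimes\bigwedge^b\Lambda_\C$, with $d_2$ induced by
the isomorphism $c_1\colon\Lambda_\C\to H^2(Y^\reg;\C)$. Thus $E_2^{1,1}=0$, and
$d_2$ is surjective onto $E_2^{2,0}$ and injective on $E_2^{0,2}$. This proves the
claim.

Let $\cC^\bullet:=(p_*\Omega^\bullet_{P/\fh})^T$. Its restriction to $Y^\reg$
computes $H^*(P_0;\C)$, so $\bH^2(\sY^\circ;\cC^\bullet)=0$ by Lemma
\ref{nakayama}. Since $H^1(\sY^\circ;\cC^0)=H^1(\sY^\circ;\cO)=0$, the second
cohomology of the complex $\Gamma(\cC^\bullet)$ injects into this group. Hence
$p^*\omega=d\alpha$ for a $T$-invariant relative 1-form $\alpha$, which we may
take to have weight $n$.

For $\xi\in\ft$, put $\mu_\xi:=\iota_\xi\alpha\in\C[\sX]$. By Cartan's formula its
relative differential vanishes. Its restriction to $Y^\reg$ is therefore a
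constant of weight $n$, that is, zero. So $\mu_\xi\in\fh^*\C[\sX]$, and comparing
weights gives $\mu_\xi\in\fh^*$. Let $\mu_1,\dots,\mu_r$ correspond to the basis
of $\ft$ dual to the $[D_i]$. Over a trivializing cover $\{U_a\}$ of $\sY^\circ$,
with fibre coordinates $t_{i,a}$, we have
$\alpha=\alpha_a+\sum_i\mu_i\,d\log t_{i,a}$ for relative forms $\alpha_a$ on
$U_a$. Then
\[
\omega=d\alpha_a\qquad\text{and}\qquad
\alpha_a-\alpha_b=\sum_i\mu_i\,d\log(t_{i,b}/t_{i,a}).
\]
Up to a nonzero constant, the relative de Rham class of $\omega$ is thus
$\sum\mu_i\,c_1(D_i)$. By Theorem \ref{nami}(d), the $\mu_i$ form a basis of
$\fh^*$.

The surjection $(p_*\Omega^1_P)^T\to\cC^1$ has kernel $\cO\otimes\fh^*$, which has
no first cohomology. So $\alpha$ lifts to an invariant absolute 1-form
$\tilde\alpha$ of weight $n$. Put $\Omega:=d\tilde\alpha$; then
$\iota_\xi\Omega=-d\mu_\xi$. A vector in the kernel of $\Omega$ is killed by every
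$d\mu_\xi$, so it is tangent to a fibre of $P\to\fh$. There $\Omega=p^*\omega$, so
the vector is generated by some $\xi\in\ft$. Then $d\mu_\xi$ vanishes at that
point, and $\xi=0$ because $P\to\fh$ is smooth. Thus $\Omega$ is symplectic on
$P$. Since $P$ is big, $\Omega$ extends to a symplectic form on $Z^\reg$.
\end{proof}

It follows that $q\colon Z\to\sX$ is a Poisson map.

\subsection{Singularities}

The following proposition is in the spirit of the log terminality of Cox rings of
varieties of Fano type \cite{GOST}. In our setting there is a direct argument.

\begin{proposition}\label{symplectic}
The variety $Z$ is a conical symplectic singularity.
\end{proposition}

\begin{proof}
The form $\kappa:=\omega^d\wedge d\mu_1\wedge\dots\wedge d\mu_r$ generates the
canonical sheaf of $\sX$. The rational form
\[
\tau:=q^*\kappa\wedge d\log t_1\wedge\dots\wedge d\log t_r
\]
does not change when the $t_i$ are multiplied by rational functions on $\sX$. It
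therefore has no zeros or poles on $P$, and generates the canonical sheaf of $Z$.
We claim that $\tau$ is regular along every prime divisor $E$ on a resolution of
$Z$.

If $E$ dominates $\sX$, then its image in $Z$ meets $P$ and the claim is clear.
Otherwise, work at the generic point of $E$, with local equation $x$. The map to
$\sX$ lifts there to a resolution of $\sX$, on which $\kappa$ is regular by Lemma
\ref{small}. So $q^*\kappa$ is regular. Its restriction to $E$ is zero, because
$\kappa$ is a top form and $E$ does not dominate $\sX$. We may thus write
\[
q^*\kappa=x\kappa_0+dx\wedge\kappa_1,\qquad
d\log t_1\wedge\dots\wedge d\log t_r=\gamma_0+\frac{dx}{x}\wedge\gamma_1,
\]
with regular forms $\kappa_i$ and $\gamma_i$. The product is regular, as claimed.

Hence $Z$ is canonical with trivial canonical sheaf, so it is rational and
Gorenstein. By Proposition \ref{form} it has symplectic singularities. The form
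$\Omega$ has positive weight for the cocharacter of Proposition \ref{conical}.
\end{proof}

\begin{proposition}\label{terminal}
The variety $Z$ is terminal.
\end{proposition}

\begin{proof}
If not, its singular locus contains a symplectic leaf $\Sigma$ of codimension 2.
The torus $T$ preserves $\Sigma$ and acts on it with moment map $\mu|_\Sigma$.

Suppose first that this action has finite kernel. Then a general point of $\Sigma$
has finite stabilizer, so $\mu|_\Sigma$ is dominant and $\Sigma$ meets the
preimage of $\fh'$. Over $\fh'$ we have $\sX=\sY$, which is $\Q$-factorial. There
$\cR$ is integral over the subalgebra indexed by Cartier classes, which is locally
a Laurent polynomial ring, so the fibres of $q$ have dimension $r$. Over $\fh'$,
the singular locus of $Z$ lies above $\sY\smallsetminus\sY^\circ$. By Lemma
\ref{small} it has codimension at least 4, a contradiction.

Otherwise $\Sigma$ is fixed by a one-dimensional subtorus $T_1\subset T$. Let
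$\phi\colon Z\to Z\quo T_1$ be the quotient. The $T_1$-orbits in $q^{-1}(\sU)$ are
free and are closed in $Z$, so the normal variety $Z\quo T_1$ has dimension
$\dim Z-1$. The map $\phi$ embeds the fixed locus, so $D:=\phi(\overline\Sigma)$
is a prime divisor. As $D$ is generically Cartier and $\phi$ is surjective,
$\phi^{-1}(D)$ contains a divisor of $Z$, and this divisor meets the big open set
$q^{-1}(\sU)$. Some fibre of $\phi$ then contains both a closed free orbit and a
fixed point. This is impossible, since each fibre has exactly one closed orbit.
\end{proof}

\subsection{Reductions}

For $\theta\in\Lambda$, the scheme-theoretic Hamiltonian reduction of $Z$ is
\[
\mu^{-1}(0)\quo_{\!\theta}\,T=\Proj\bigoplus_{k\ge0}\cR_{k\theta}/\fh^*\cR_{k\theta}.
\]

\begin{proposition}\label{reductions}
Every crepant projective partial resolution $X'\to X$ is isomorphic, as a Poisson
scheme over $X$, to $\mu^{-1}(0)\quo_{\!\theta}\,T$ for some $\theta\in\Lambda$.
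\end{proposition}

\begin{proof}
The ring $\cR$ and the ideal $\fh^*\cR$ depend only on $\sX\to\fh$ and $\Lambda$.
By Theorem \ref{nami}(e), we may therefore compute them using a terminalization
$Y$ that dominates $X'$. Let $L$ be the pullback to $Y$ of an ample line bundle
$L'$ on $X'$, and extend it to $\sL$ on $\sY$. After passing to a power, the class
$\theta$ of $\sL$ lies in $\Lambda$. By \eqref{KV} and Lemma \ref{nakayama}(2),
restriction gives isomorphisms
\[
\cR_{k\theta}/\fh^*\cR_{k\theta}\cong\Gamma(Y;L^k)=\Gamma(X';L'^k)\qquad(k\ge0),
\]
which are compatible with multiplication. The reduction is thus $X'$. Its Poisson
structure is the right one because both structures pull back from $X$ on a dense
open set.
\end{proof}

This completes the proof of Theorem \ref{A}.

\subsection{Quantizations}\label{sec:quant}

A {\bf filtered quantization} of $X$ is a filtered algebra whose commutator lowers
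degree by $n$, together with a graded Poisson isomorphism from its associated
graded to $\C[X]$. Losev \cite[3.4, 3.5]{Los22} shows that these are classified by
$\fh/W$, and that they are the fibres of a universal family over $\C[\fh]^W$. Any
flat filtered family with base ring $B$ is pulled back along a filtered map
$\C[\fh]^W\to B$, whose associated graded classifies the underlying Poisson
deformation.

\begin{proof}[Proof of Corollary \ref{A1}]
The cone $Z$ is its own terminalization, so Theorem \ref{nami} gives
$H^2(Z^\reg;\C)=\Cl(Z)\otimes\C=0$. Thus $Z$ has a unique filtered quantization
$A$, the section ring of the canonical quantization of $Z^\reg$. By
\cite[\S\S 3.1, 3.4]{BPW}, the action of $T$ lifts to $A$, with a quantized moment
map $\eta\colon\ft\to A^T$. The algebra $A^T$ is a filtered family over
$\C[\ft^*]$ with $\gr A^T=\C[\sX]$; we rescale its filtration to match the
original grading. The fibre at $\lambda\in\ft^*$ is the quantum Hamiltonian
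reduction $A^T/\langle\eta(\xi)-\lambda(\xi)\mid\xi\in\ft\rangle$.

By Theorem \ref{nami}(e), the associated graded of the classifying map
$\C[\fh]^W\to\C[\ft^*]$ is the inclusion of $\C[\fh]^W$ in $\C[\fh]$. The
classifying map is therefore injective and finite, so $\ft^*\to\fh/W$ is
surjective.
\end{proof}

\section{Hyperk\"ahler metrics}\label{sec:metrics}

For a complex torus $G$, we write $G_c$ for its maximal compact subgroup.

\subsection{Cones}

We use the standard notion of a singular {\bf Calabi--Yau cone} \cite{DS}. This is
an affine klt variety $C$ with an action of a torus $R$, a real cocharacter
$\zeta$ of $R$ for which $\C[C]$ is positively graded, and an $R_c$-invariant
plurisubharmonic function $\rho\ge0$, such that:
\begin{itemize}
\item $\rho$ is homogeneous of degree 2 for $\zeta$, and $\log\rho$ is locally
bounded away from the vertex;
\item away from the vertex and the singular locus, $\rho$ is smooth and
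$i\partial\bar\partial\rho$ is a K\"ahler form whose top power is the canonical
volume form.
\end{itemize}
The metric is then a Ricci-flat cone, and $\sqrt\rho$ is a constant multiple of
its radius. We always take $R$ to be the smallest torus containing the flow of
$\zeta$. We need two results on such cones.

\begin{theorem}[Odaka {\cite{Oda}}]\label{odaka}
Every symplectic singularity is formally isomorphic to the vertex of a Calabi--Yau
cone whose metric is hyperk\"ahler on the smooth locus.
\end{theorem}

The second is the singular version of Matsushima's theorem; see
\cite[Theorem 5.2]{BBEGZ} for rational $\zeta$ and the appendix of \cite{DS} for
general $\zeta$.

\begin{theorem}\label{matsushima}
Let $H$ be the identity component of the group of automorphisms of a Calabi--Yau
cone that commute with $R$. Then $H$ is the complexification of the compact
subgroup $K\subset H$ that preserves $\rho$.
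\end{theorem}

As stated, Theorem \ref{odaka} takes no account of a given symplectic form or
torus action. The next proposition supplies both compatibilities. Its first step
is Moser's argument, which Namikawa used in a similar way in \cite{Nam13}. Put
$\hat T:=\bS\times T$.

\begin{proposition}\label{adapted}
The variety $Z$ has the structure of a Calabi--Yau cone such that $R$ commutes
with $\hat T$, the function $\rho$ is $\hat T_c$-invariant, and
$(i\partial\bar\partial\rho,\operatorname{Re}\Omega,\operatorname{Im}\Omega)$ is a
hyperk\"ahler triple.
\end{proposition}

\begin{proof}
Let $(\hat\cO,\fm)$ be the completed local ring of $Z$ at its vertex, and put
$2N:=\dim Z$. Identify $\hat\cO$ with the completed local ring of a cone $C$ as in
Theorem \ref{odaka}, and let $\sigma$ be the holomorphic symplectic form of its
hyperk\"ahler structure. A parallel holomorphic 2-form on a cone is homogeneous of
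degree 2 for $\zeta$. It is therefore algebraic and is rescaled by $R$. In
particular this applies to $\sigma$.

\smallskip\noindent
{\em Step 1: we may assume that $\sigma=\Omega$ on $\hat\cO$.}
We work with reflexive forms, that is, forms defined on the smooth locus. First
note that on a klt cone, the contraction of a 1-form $\gamma$ with the Euler field
of a positive grading vanishes at the vertex. Indeed, we may assume that the
grading is integral and that $\gamma$ has weight zero, so that the contraction is
a constant $c$. Then $\gamma$ restricts to $c\,dt/t$ on a general orbit. But
$\gamma$ is regular on a resolution \cite[1.4]{GKKP}, to which the orbit map from
$\mathbb A^1$ lifts, so $c=0$.

Let $E$ and $E'$ be the Euler fields of $Z$ and $C$, scaled so that
$\Omega=d\iota_E\Omega$ and $\sigma=d\iota_{E'}\sigma$. Put
$\gamma:=\iota_{E'}\sigma-\iota_E\Omega$. The value of
$((1-c)\Omega+c\sigma)^N/\Omega^N$ at the vertex is a polynomial in $c$ that is
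nonzero at $0$ and at $1$. Choose a smooth path $c(s)$ from $0$ to $1$ in $\C$
that avoids its roots. Then $\Omega_s:=\Omega+c(s)\,d\gamma$ is nondegenerate, so
there are derivations $\xi_s$ of $\hat\cO$ with
$\iota_{\xi_s}\Omega_s=-c'(s)\gamma$. If $f\in\hat\cO$ and $\iota_v\Omega_s=df$,
then
\[
\xi_s(f)=c'(s)\big(\sigma(E',v)-\Omega(E,v)\big)\in\fm
\]
by the preceding paragraph. So $\xi_s$ acts on every $\hat\cO/\fm^k$, and
integrates to a family of automorphisms $\varphi_s$ of $\hat\cO$. Cartan's formula
shows that $\varphi_s^*\Omega_s$ is constant, whence $\varphi_1^*\sigma=\Omega$.

\smallskip\noindent
{\em Step 2: we may assume that $C=Z$ and that $R$ commutes with $\hat T$.}
Both tori map to the group of automorphisms of $\hat\cO$ that rescale $\Omega$.
This pro-algebraic group is an extension of a closed subgroup of
$\operatorname{GL}(\fm/\fm^2)$ by a pro-unipotent group, so its maximal tori are
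conjugate. After a conjugation, $R$ commutes with $\hat T$. The conjugating
element may be taken to fix $\Omega$, since we can multiply it by an element of
$R$. Each of the two tori has finite dimensional weight spaces in $\hat\cO$, and
these are preserved by the other. The two tori thus have the same locally finite
vectors, which means that $\C[Z]=\C[C]$.

\smallskip\noindent
{\em Step 3: we may assume that $\rho$ is $\hat T_c$-invariant.}
Let $K\subset H$ be as in Theorem \ref{matsushima}. The space $V$ of parallel
holomorphic 2-forms is $K$-stable, hence $H$-stable, and the pointwise norm is a
$K$-invariant Hermitian norm on $V$. The group $H$ rescales $\Omega^N$ by a
character; let $H_1$ be its kernel. In a suitable unitary coframe, any element of
$V$ has the form $\sum_{j=1}^N a_j\,e_{2j-1}\wedge e_{2j}$ with $a_j\ge0$. For
$\Omega$ the $a_j$ are all equal, and along the orbit $H_1\Omega$ their product is
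constant. By the inequality of arithmetic and geometric means, $\Omega$ has
minimal norm in this orbit. By Kempf and Ness \cite{KN}, its stabilizer $H_\Omega$
is therefore the complexification of $K_\Omega$.

The elements of $H$ that rescale $\Omega$ form the group $H_\Omega R$, in which
$K_\Omega R_c\subset K$ is a maximal compact subgroup. This group contains the
image of $\hat T_c$. As $R$ is central, some $g\in H_\Omega$ satisfies
$g\hat T_cg^{-1}\subset K$. We replace $\rho$ by $\rho\circ g$.
\end{proof}

Choose generators $f_j$ of $\cR$ that are homogeneous for $\hat T\times R$, with
$T$-weights $\chi_j$ and $\zeta$-degrees $w_j>0$. By homogeneity there is a
constant $c>0$ such that
\begin{equation}\label{compare}
c^{-1}\sum_j|f_j|^{2/w_j}\;\le\;\rho\;\le\;c\sum_j|f_j|^{2/w_j}.
\end{equation}

\subsection{Quotients}

From now on $Y$ is smooth, so that $\sY^\circ=\sY$ by the argument of Lemma
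\ref{small}. If $r=0$, then $Y=X$ is a symplectic vector space with a linear
action of $\bS$, and Theorem \ref{B} is clear. We assume that $r>0$; then $P$
avoids the vertex and $\rho$ is smooth on $P$.

Fix $\theta$ in the ample cone of $Y$, which is an open subset of
$\Lambda_\R=H^2(Y;\R)$. Through Lemma \ref{class}, it defines a class on every
fibre $Y_\lambda=\pi^{-1}(\lambda)$. For $z\in Z$, let
$\Delta(z)\subset\Lambda_\R$ be the cone spanned by those $\chi_j$ for which
$f_j(z)\ne0$.

\begin{lemma}\label{stable}
If $z\in P$, then $\theta$ lies in the interior of $\Delta(z)$. If $z\notin P$,
then $\theta\notin\Delta(z)$.
\end{lemma}

\begin{proof}
If $z\in P$, then some power of each ample line bundle has a section that does not
vanish at $p(z)$. So $\Delta(z)$ contains the whole ample cone. Conversely,
suppose that the rational cone $\Delta(z)$ meets the ample cone. Then it contains
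a rational ample class, so $f(z)\ne0$ for some $f\in\cR_\chi$ with $\chi$ ample.
The locus $\{f\ne0\}\subset\sY$ is affine, so its preimage in $P$ is affine with
coordinate ring $\cR[f^{-1}]$. Hence $z\in P$.
\end{proof}

Let $\mathfrak a:=\operatorname{Hom}(\Lambda,\R)$. For $z\in P$ and
$a\in\mathfrak a$, put
\[
F_z(a):=\rho(e^az)-\langle\theta,a\rangle,\qquad
\langle m(z),a\rangle:=\frac{d}{ds}\Big|_{s=0}\rho(e^{sa}z).
\]
Up to a constant factor, $m$ is a moment map for the action of $T_c$ on
$(P,i\partial\bar\partial\rho)$. Let $M:=m^{-1}(\theta)\subset P$.

\begin{lemma}\label{level}
Each $T$-orbit in $P$ meets $M$ in exactly one $T_c$-orbit, and the function
$\rho$ is proper on $M$.
\end{lemma}

\begin{proof}
The function $F_z$ is strictly convex, because $\rho$ is $T_c$-invariant and
strictly plurisubharmonic and $T$ acts freely on $P$. Let $a\ne0$. If
$\langle\chi_j,a\rangle>0$ for some $j$ with $f_j(z)\ne0$, then $\rho(e^{sa}z)$
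grows exponentially in $s$, by \eqref{compare}. If not, then
$\langle\theta,a\rangle<0$ by Lemma \ref{stable}. In both cases
$F_z(sa)\to\infty$. Thus $F_z$ has a unique critical point, which is its minimum.
This is the first claim.

Now let $z_k\in M$ be a sequence on which $\rho$ is bounded. By \eqref{compare},
we may assume that it converges to a point $z\in Z$. Since $M$ is closed in $P$,
it is enough to show that $z\in P$. If not, then Lemma \ref{stable} provides
$a\in\mathfrak a$ which is non-positive on $\Delta(z)$ and has
$\langle\theta,a\rangle>0$. For each fixed $s>0$, \eqref{compare} gives
\[
\limsup_{k\to\infty}F_{z_k}(sa)\;\le\;c\sum_j|f_j(z)|^{2/w_j}-s\langle\theta,a\rangle,
\]
and the right side is negative for large $s$. But $z_k\in M$, so
$F_{z_k}(sa)\ge F_{z_k}(0)=\rho(z_k)\ge0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Identify $\fh$ with $\ft^*$ as in Proposition \ref{form}, and put
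$M_\lambda:=M\cap\mu^{-1}(\lambda)$. By Proposition \ref{adapted}, $P$ is a
hyperk\"ahler manifold on which $T_c$ acts freely, preserving all three forms, and
$M_\lambda$ is a level set of the hyperk\"ahler moment map. By \cite{HKLR}, the
quotient $M_\lambda/T_c$ is hyperk\"ahler. By Lemma \ref{level}, the holomorphic
map
\[
M_\lambda/T_c\longrightarrow\big(P\cap\mu^{-1}(\lambda)\big)/T=Y_\lambda
\]
is bijective, hence biholomorphic. By Proposition \ref{form}, it identifies the
reduced holomorphic symplectic form with $\omega|_{Y_\lambda}$.

The function $\sqrt\rho$ has bounded gradient on $P$, being a multiple of the
radius, and it is proper on $M_\lambda$ by Lemma \ref{level}. So $M_\lambda$ is
complete in the induced metric, and so is its quotient by $T_c$.

For a local holomorphic section $u$ of $P$ over $Y_\lambda$, the reduced K\"ahler
form is $i\partial\bar\partial\phi_u$, where $\phi_u(y):=\min F_{u(y)}$. Replacing
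$u$ by $gu$ adds $\langle\theta,\log|g|\rangle$ to $\phi_u$. The K\"ahler class is
therefore $\theta$ times a universal positive constant, and we rescale $\theta$ to
remove this constant. Finally, $\bS_c$ preserves $\rho$, $m$ and $\mu^{-1}(0)$, so
it acts on $Y=M_0/T_c$ by isometries.
\end{proof}

\end{document}
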